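\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\he}{\hat{e}}
\newcommand{\hX}{\widehat{X}}

\title[Transcendental growth for every generating set]{Finitely Presented Solvable Groups with Transcendental Growth for Every Generating Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $b(n)$ be the growth function of a finitely generated group and let $\lambda$ be its exponential growth rate. For each $m\geq 1$ we construct a finitely presented, 3-step solvable, linear group in which $b(n)\geq \lambda^n\exp(c(\log n)^{m+1})$ for every finite generating set, where $c>0$ depends on the generating set. It follows that the growth series of this group is never rational, algebraic or even D-finite, although its word problem is solvable in polynomial time. The same holds for every commensurable group. The proof adapts the decomposition into types and heights used for torus bundles to the case of unipotent monodromy.
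\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $\Gamma$ be a group with a finite generating set $S=S^{-1}$. Whether $\Gamma$ grows exponentially does not depend on $S$, but the analytic nature of its growth series can. One may therefore hope that in any reasonable group some generating set will have a well-behaved series. We show that this hope fails for finitely presented solvable groups of matrices, even if we may pass to a commensurable group and ask only that the series satisfy a linear differential equation.

\subsection{Transcendental Growth and the Correction Factor}
Write $B(n)$ for the ball of radius $n$ about the identity, and $b_{\Gamma,S}(n)$ for its cardinality. The \emph{growth series} and the \emph{growth rate} of $(\Gamma,S)$ are
\[P_{\Gamma,S}(z)=\sum_{n\geq0}b_{\Gamma,S}(n)z^n,\qquad \lambda_{\Gamma,S}=\lim_{n\to\infty}b_{\Gamma,S}(n)^{1/n}.\]
A power series is \emph{D-finite} if it satisfies a nontrivial linear differential equation with polynomial coefficients. Rational series are algebraic, and algebraic series are D-finite.

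Since $b_{\Gamma,S}$ is submultiplicative, the \emph{correction factor} $b_{\Gamma,S}(n)/\lambda_{\Gamma,S}^n$ is at least $1$ and grows subexponentially. If the growth series is D-finite, the correction factor is bounded by a polynomial (Lemma \ref{dfinite}). We consider the following two questions.

\begin{quote}
Does every finitely presented group with solvable word problem have a generating set whose growth series is algebraic, or at least D-finite? Does it have a generating set whose correction factor is polynomially bounded?
\end{quote}

The answer to both is no. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

\begin{thm}\label{main1}
For every $m\geq1$ there is a finitely presented, torsion-free, 3-step solvable group $G_m\leq GL(4m+4,\R)$ with the following property. If $\Gamma$ is commensurable with $G_m$ and $S$ is any finite generating set of $\Gamma$, then there is $c>0$ such that
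\[b_{\Gamma,S}(n)\ \geq\ \lambda_{\Gamma,S}^{\,n}\,\exp\!\big(c(\log n)^{m+1}\big)\]
for all sufficiently large $n$.
\end{thm}

The groups $G_m$ are written down in Section \ref{groups}. The smallest is a group of upper triangular $8\times8$ matrices over $\Z[x,x^{-1},(1+x)^{-1}]$. Multiplying matrices solves the word problem of $G_m$ in polynomial time.

\begin{corollary}\label{cor}
Let $\Gamma$ be commensurable with some $G_m$. Then for every finite generating set $S$ the series $P_{\Gamma,S}$ is not D-finite. In particular it is transcendental.
\end{corollary}

The mechanism is already visible in torus bundles over the circle, where it forces a polynomial correction.

\begin{thm}\label{main2}
Suppose $A\in SL(N,\Z)$ has an eigenvalue off the unit circle. Let $K$ be the number of complex Jordan blocks of $A$ which have size at least two and whose eigenvalue is a root of unity. If $\Gamma$ is commensurable with $\Z^N\rtimes_A\Z$ and $S$ is any finite generating set of $\Gamma$, then $b_{\Gamma,S}(n)\geq c\,n^K\lambda_{\Gamma,S}^n$ for some $c>0$ and all $n\geq 1$.
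\end{thm}

\begin{rmk}
Our method needs an infinite ascending chain of normal subgroups to produce a superpolynomial correction. Polycyclic groups and finitely generated metabelian groups have no such chain \cite{Ha54}. We do not settle the questions above for those classes, nor for nilpotent groups.
\end{rmk}

\subsection{Background}
The growth series is rational for every generating set in hyperbolic groups \cite{Ca84}, in virtually abelian groups \cite{Be83}, and in the Heisenberg group \cite{DS19}. In hyperbolic groups the correction factor is moreover bounded \cite{Co93}. Among solvable groups of exponential growth, rationality for particular generating sets has been proved for the groups $BS(1,n)$ \cite{Bra94,CEG94} and for finite index subgroups of 3-dimensional \textbf{Sol} groups \cite{Pu06}. Bregman \cite{Br15} extended the latter result to $\Z^N\rtimes_A\Z$ whenever $A$ has distinct eigenvalues, none on the unit circle.

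In the other direction, Parry \cite{Pa92} found wreath products whose natural growth series is algebraic and irrational. Stoll \cite{St96} proved that the five-dimensional Heisenberg group has transcendental growth for its standard generators. These results concern particular generating sets, and Stoll showed that his group has rational growth for a different one.

Less is available if one wants to exclude all generating sets at once. The table in \cite[Section 1.1]{DS19} lists two obstructions, intermediate growth and an unsolvable word problem, and the same two are recalled in \cite{Br15}. Both obstruct D-finiteness as well as rationality, the second in the finitely presented case. The first never occurs in solvable or linear groups \cite{Mi68,Wo68,Ti72}. The second does occur in a finitely presented 3-step solvable group \cite{Kh81}, as Putman points out in \cite{Pu06}, but the groups $G_m$ are not subject to it. We know of no earlier finitely presented group with solvable word problem whose growth series is transcendental for every generating set.

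Our starting point is the bookkeeping in \cite{Br15}, which goes back to Grayson \cite{Gr83} and Putman \cite{Pu06}. A word in a torus bundle group traces out a sequence of \emph{heights} in the base. A fiber generator read at height $h$ contributes $z^h$ to a Laurent polynomial, and the \emph{type} of the word, meaning its fiber component, is this polynomial modulo the characteristic polynomial of the monodromy. We use this description twice.

First, a word whose heights stay small can represent only a few elements. This is a counting version of the estimate behind the failure of almost convexity in \cite{CFGT89} and \cite[Lemma 7.2]{Br15}. It shows that most geodesics pass through many heights. Second, the monomials $z^h$ remain distinct modulo $(z-1)^2$. So if the monodromy has a unipotent block, a letter inserted into a geodesic records the height at which it was inserted. This multiplies the number of elements by a power of $n$, at bounded cost in length, while the unipotent block has no effect on the growth rate. Infinitely many such blocks give a superpolynomial correction.

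To fit infinitely many blocks into a finitely presented group, we combine the matrix groups of Abels \cite{Ab79} with the ring used by Baumslag \cite{Ba72}. Abels groups over general rings have been studied by Strebel and by Santos Rego; see \cite{SR22}. Our groups differ from those by a unipotent twist in the first diagonal entry, so we prove finite presentability in full. The commutator calculations follow the pattern of \cite{Ab79} and \cite{Ba72}.

\subsection{Outline}
The paper has two parts.

\textbf{Part I}: Section \ref{series} relates D-finiteness to the correction factor, and bounds from below the growth of a quotient by a subgroup of subexponential relative growth. Section \ref{types} contains the main estimate, Proposition \ref{key}, and the proof of Theorem \ref{main2}.

\textbf{Part II}: We define $G_m$ in Section \ref{groups} and show that it is finitely presented in Section \ref{pres}. In Section \ref{final} we apply the main estimate to $G_m$ and prove Theorem \ref{main1} and Corollary \ref{cor}.

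\bigskip
\begin{center}\Large\textbf{Part I: An Obstruction to D-finite Growth}\end{center}

\section{Growth Series and Growth Rates}\label{series}

In this section $\Gamma$ and $S$ are fixed. We write $|\gamma|$ for word length and abbreviate $b=b_{\Gamma,S}$, $\lambda=\lambda_{\Gamma,S}$ and $P=P_{\Gamma,S}$. By Fekete's lemma, $b(n)\geq\lambda^n$ for all $n$.

\subsection{D-finite series}
We will use the following theorem on $G$-functions, due to Andr\'e, the Chudnovskys and Katz. Garrabrant and Pak \cite{GP17} have applied it to cogrowth series.

\begin{thm}[\cite{CC85}, \cite{Ka70}; see \cite{An00}, Section 3]\label{ACK}
Suppose $f\in\Z[[z]]$ is D-finite and has positive radius of convergence. Then a nonzero linear differential operator of minimal order annihilating $f$, with coefficients in $\overline{\Q}(z)$, has only regular singular points.
\end{thm}

\begin{lemma}\label{dfinite}
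If $P$ is D-finite, then $b(n)\leq Cn^k\lambda^n$ for some constants $C,k$ and all $n\geq1$.
\end{lemma}

\begin{proof}
The radius of convergence of $P$ is $1/\lambda$. By Theorem \ref{ACK}, the point $1/\lambda$ is an ordinary or regular singular point of an equation satisfied by $P$. Solutions have moderate growth at such a point, so $P(z)\leq C'(1-\lambda z)^{-k}$ for $0\leq z<1/\lambda$ and suitable $C',k$. The coefficients of $P$ are positive, so $b(n)z^n\leq P(z)$. Taking $z=(1-1/n)/\lambda$ with $n\geq2$ gives $b(n)\leq 4C'n^k\lambda^n$.
\end{proof}

For algebraic $P$, the bound on $P(z)$ comes from a Puiseux expansion, and Theorem \ref{ACK} is not needed.

\subsection{Thin subgroups}

\begin{definition}
A subgroup $M\leq\Gamma$ is \textbf{thin} if $\#(M\cap B(n))^{1/n}\to1$ as $n\to\infty$.
\end{definition}

Thinness does not depend on $S$, and it passes to subgroups of $M$. If $M$ lies in a finite index subgroup $H\leq\Gamma$, then $M$ is thin in $H$ if and only if it is thin in $\Gamma$, because the two word lengths on $H$ agree up to a multiplicative constant.

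Fix a finite index subgroup $H\leq\Gamma$ and a set $\Theta\ni1$ of representatives for the cosets $H\gamma$. Put $C_0=\max_{\theta\in\Theta}|\theta|$. For $M\leq H$, let $b_M(n)$ be the number of cosets $M\gamma$ which meet $B(n)$. The next lemma is a form of the familiar fact that dividing by a thin normal subgroup preserves the growth rate. What matters for us is that the bound is uniform in $M$.

\begin{lemma}\label{thin}
If $M$ is a thin normal subgroup of $H$, then $b_M(n+C_0)\geq\lambda^n$ for all $n\geq0$.
\end{lemma}

\begin{proof}
We may assume $n\geq1$. Write any $\gamma\in\Gamma$ as $p\theta$ with $p\in H$ and $\theta\in\Theta$. Since $p$ normalizes $M$,
\[M\gamma B(n)=pM\theta B(n)\subseteq pMB(n+C_0),\]
so $M\gamma B(n)$ is a union of at most $b_M(n+C_0)$ cosets of $M$. By induction, $b_M(jn)\leq b_M(n+C_0)^j$ for all $j\geq1$.

If $\gamma,\gamma'\in B(jn)$ lie in the same coset, then $\gamma'\gamma^{-1}\in M\cap B(2jn)$. Therefore
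\[\lambda^{jn}\leq b(jn)\leq b_M(n+C_0)^j\cdot\#(M\cap B(2jn)).\]
Take $j$th roots and let $j\to\infty$.
\end{proof}

\section{Types and Heights}\label{types}

\subsection{Sheared subgroups}
Let $G$ be a finitely generated group with a word length $|\cdot|_G$, and let $\hgt:G\to\Z^d$ be a homomorphism. We call $\hgt(g)$ the \textbf{height} of $g$, and we give $\Z^d$ the sup norm $\|\cdot\|$. If $W$ is an abelian group, $w\in W$ and $h=(h_1,\dots,h_d)\in\Z^d$, we write $wh=(h_1w,\dots,h_dw)\in W^d$.

\begin{definition}
A normal subgroup $Y\leq G$ is \textbf{sheared} if it can be identified with $W^d\times W$, for some torsion-free abelian group $W$, so that
\begin{equation}\label{shear}
g\,(v,w)\,g^{-1}=(v+w\hgt(g),\,w)\qquad\text{for all } g\in G,\ v\in W^d,\ w\in W.
\end{equation}
We call $w$ the \textbf{last coordinate} of $(v,w)$. For a subgroup $W'\leq W$ we put $Y(W')=(W')^d\times W'$.
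\end{definition}

By \eqref{shear}, each $Y(W')$ is normal in $G$. When $d=1$ and $W=\Z$, the group $Y$ is the module $\Z[z,z^{-1}]/(z-1)^2$, and a Laurent polynomial $t$ has type $(t'(1),t(1))$.

\begin{definition}
Let $F\subset G$ be finite. A product $f_1\cdots f_j$ of elements of $F$ is \textbf{$r$-confined} if $\|\hgt(f_1\cdots f_i)\|\leq r$ for all $i\leq j$. We write $\kappa_F(n,r)$ for the number of elements of $G$ that equal an $r$-confined product of at most $n$ elements of $F$.
\end{definition}

\subsection{The main estimate}

\begin{proposition}\label{key}
Let $Y\leq G$ be a sheared subgroup all of whose finitely generated subgroups are thin in $G$. Let $\Gamma$ be commensurable with $G$, and let $S$ be a finite generating set of $\Gamma$. Then there are a finite set $F\subset G$ and an integer $C\geq1$ with the following property.

Suppose $K\geq1$ and the last coordinates of $u_1,\dots,u_K\in Y$ are linearly independent over $\Z$. Put $\ell=\sum_k|u_k|_G$. Then for all $n\geq C$ and $r\geq1$,
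\[b_{\Gamma,S}(n+C\ell)\ \geq\ \Big(\lambda_{\Gamma,S}^{\,n-C}-C\kappa_F(n,r)\Big)\Big(\frac rC\Big)^{K}.\]
\end{proposition}

\begin{proof}
Let $H$ be a common finite index subgroup of $G$ and $\Gamma$. We use the notation of Section \ref{series}. Set
\[F=H\cap\{\theta s\theta'^{-1}\mid \theta,\theta'\in\Theta,\ s\in S\},\qquad C_1=1+\max_{f\in F}\|\hgt(f)\|.\]
Choose $a\geq1$ such that $g^a\in H$ for every $g\in G$. Since $H$ is undistorted in $G$ and in $\Gamma$, there is $C_2$ with $|g^a|\leq C_2|g|_G$ for all $g\in G$. None of these choices depends on $K$ or on the $u_k$.

\smallskip
\textbf{Step 1:} \emph{Heights along a word.}

Given a word $s_1\cdots s_j$ over $S$ with $j\leq n$, write its prefixes as
\[s_1\cdots s_i=p_i\theta_i,\qquad p_i\in H,\ \theta_i\in\Theta,\quad 0\leq i\leq j.\]
Then $p_0=1$ and $p_{i-1}^{-1}p_i=\theta_{i-1}s_i\theta_i^{-1}\in F$. Call the word \emph{low} if $\|\hgt(p_i)\|\leq r$ for all $i$, and \emph{high} otherwise.

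Low words of length at most $n$ represent at most $\#\Theta\cdot\kappa_F(n,r)$ elements of $\Gamma$. Along a high word, $\|\hgt(p_i)\|$ moves from $0$ to a value greater than $r$ in steps of size at most $C_1$. Hence $\hgt(p_i)$ takes at least $r/C_1$ distinct values.

\smallskip
\textbf{Step 2:} \emph{Many cosets are reached by high words.}

Write $u_k=(v_k,w_k)$, and let $W'\leq W$ be generated by all the coordinates of $u_1,\dots,u_K$. Then $Y(W')$ is finitely generated, so it is thin. Thus $M=Y(W')\cap H$ is a thin normal subgroup of $H$, and it contains each $u_k^a$.

By Lemma \ref{thin}, for $n\geq C_0$ at least $\lambda^{n-C_0}$ cosets $M\gamma$ meet $B(n)$. For each of them, choose a word of length at most $n$ representing one of its elements. The chosen words represent distinct elements. By Step 1, at least
\[\lambda^{n-C_0}-\#\Theta\cdot\kappa_F(n,r)\]
of them are high.

\smallskip
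\textbf{Step 3:} \emph{Each of these cosets contains many short elements.}

Let $s_1\cdots s_j$ be one of the chosen high words, and let $\gamma$ be the element it represents. Pick a set $I$ of at least $r/C_1$ indices at which the heights $\hgt(p_i)$ are distinct.

Given $(i_1,\dots,i_K)\in I^K$, insert for each $k$ a shortest word for $\theta_{i_k}^{-1}u_k^a\theta_{i_k}$ after the $i_k$th letter. The new word has length at most
\[n+\sum_{k=1}^K(C_2|u_k|_G+2C_0)\leq n+(C_2+2C_0)\ell,\]
since each $|u_k|_G\geq1$. As $M$ is abelian, the new word represents $y\gamma$, where
\[y=\prod_{k=1}^Kp_{i_k}u_k^ap_{i_k}^{-1}=a\sum_{k=1}^K\big(v_k+w_k\hgt(p_{i_k}),\ w_k\big)\in M.\]
The $w_k$ are linearly independent, so $y$ determines each $\hgt(p_{i_k})$, and hence each $i_k$. Thus $M\gamma$ contains at least $(r/C_1)^K$ elements of $B(n+(C_2+2C_0)\ell)$.

\smallskip
Distinct cosets are disjoint. Steps 2 and 3 therefore prove the proposition, with $C$ any integer that is at least $\#\Theta$, $C_1$ and $C_2+2C_0$.
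\end{proof}

\subsection{Torus bundles}

\begin{proof}[Proof of Theorem \ref{main2}]
For $K=0$ the claim is Fekete's lemma, so assume $K\geq1$. Replacing $A$ by a power changes neither $K$ nor the commensurability class of the group. We may therefore assume that $1$ is the only root of unity among the eigenvalues. Let $G=\Z^N\rtimes_A\Z$, and let $\hgt$ be the projection to $\Z$. The group $G$ is polycyclic and not virtually nilpotent, so $\lambda=\lambda_{\Gamma,S}>1$ by \cite{Wo68}.

Choose integer vectors $u_1,\dots,u_K\in\ker(A-I)^2$ which are independent modulo $\ker(A-I)$. The $2K$ vectors $(A-I)u_k$ and $u_k$ are then independent, and $A^hu_k=u_k+h(A-I)u_k$. So they span a sheared subgroup $Y$ with $W=\Z^K$, in which the last coordinates of the $u_k$ are independent.

Project $\Q^N$ onto the generalized $1$-eigenspace of $A$ along the other generalized eigenspaces. This induces a homomorphism from $G$ onto a finitely generated nilpotent group, and the homomorphism is injective on $Y$. Nilpotent groups have polynomial growth \cite{Wo68}, so $Y$ is thin.

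Let $F$ and $C$ be given by Proposition \ref{key}. The fiber component of an $r$-confined product of at most $n$ elements of $F$ is a sum of at most $n$ vectors $A^hv$, where $|h|\leq r$ and $v$ lies in a fixed finite set. So there is $D>1$ such that, for $r\geq1$,
\[\kappa_F(n,r)\leq(2r+1)(2nD^r+1)^N.\]
Choose $\varepsilon>0$ with $D^{\varepsilon N}<\lambda$. Then $\kappa_F(n,\varepsilon n)=o(\lambda^n)$. Proposition \ref{key} with $r=\varepsilon n$ gives
\[b_{\Gamma,S}(n+C\ell)\geq\tfrac12\lambda^{n-C}(\varepsilon n/C)^K\]
for large $n$. Since $\ell$ is fixed, the theorem follows.
\end{proof}

\bigskip
\begin{center}\Large\textbf{Part II: Finitely Presented Examples}\end{center}

\section{The Groups $G_m$}\label{groups}

\subsection{Definition}
Fix $m\geq1$. Let $x_1,\dots,x_m$ be indeterminates, put $y_i=1+x_i$, and let
\[R=\Z[x_1^{\pm1},y_1^{\pm1},\dots,x_m^{\pm1},y_m^{\pm1}]\subset\Q(x_1,\dots,x_m).\]
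By unique factorization, the $x_i$ and $y_i$ form a basis of a free abelian subgroup $U\leq R^\times$. We call the elements of $U$ \emph{monomials}, and write $\|\mu\|$ for the largest absolute value of an exponent in $\mu\in U$. As a ring, $R$ is the quotient of the group ring $\Z[U]$ by the relations $y_i=1+x_i$.

Let $T=U\times U$ and $d=4m$, and let $h:T\to\Z^d$ be the isomorphism that lists exponents. The group $T$ acts on $V=\Z^d\times\Z$ by
\[\rho(\tau)=\begin{pmatrix}I_d&h(\tau)\\0&1\end{pmatrix}.\]

\begin{definition}
The group $G=G_m$ consists of all matrices over $R$ of the form
\[\begin{pmatrix}\rho(\tau)&*&*&*\\0&p&*&*\\0&0&q&*\\0&0&0&1\end{pmatrix},\qquad\tau=(p,q)\in T.\]
The diagonal blocks have sizes $d+1,1,1,1$. The stars in the first row are arbitrary columns in $V\otimes R=R^{d+1}$, and the other stars are arbitrary elements of $R$. The height of this matrix is $h(\tau)$.
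\end{definition}

We identify $T$ with the block diagonal subgroup. Then $G=\cN\rtimes T$, where $\cN$ consists of the matrices with $\tau=1$. The group $\cN$ is torsion-free and nilpotent of class $3$, hence metabelian. So $G$ is torsion-free and solvable of derived length at most $3$. Sending the $x_i$ to algebraically independent real numbers embeds $G$ in $GL(4m+4,\R)$.

\subsection{Root subgroups}
For $1\leq i<j\leq4$, let $L_{ij}=V$ if $i=1$, and $L_{ij}=\Z$ otherwise. For $\xi\in L_{ij}\otimes R$, let $e_{ij}(\xi)\in\cN$ be the matrix whose only nonzero off-diagonal block is $\xi$, in position $(i,j)$. These matrices form a subgroup $X_{ij}\cong L_{ij}\otimes R$, and the six subgroups $X_{ij}$ generate $\cN$. With the convention $[a,b]=aba^{-1}b^{-1}$,
\begin{equation}\label{steinberg}
[e_{ij}(\xi),e_{jk}(\eta)]=e_{ik}(\xi\eta),\qquad [X_{ij},X_{kl}]=1\ \text{ if }j\neq k\text{ and }i\neq l.
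\end{equation}
For $\tau=(p,q)\in T$ we have
\begin{equation}\label{torus}
\tau e_{ij}(\xi)\tau^{-1}=e_{ij}\big(\chi_{ij}(\tau)\rho_{ij}(\tau)\xi\big).
\end{equation}
Here $\rho_{ij}=\rho$ if $i=1$, and $\rho_{ij}$ is trivial otherwise. The characters are
\[\chi_{12}=p^{-1},\quad\chi_{13}=q^{-1},\quad\chi_{14}=1,\quad\chi_{23}=pq^{-1},\quad\chi_{24}=p,\quad\chi_{34}=q.\]

The corner subgroup $Y=X_{14}=R^d\times R$ is central in $\cN$, and $T$ acts on it through $\rho$. Hence $Y$ is sheared, with $W$ the additive group of $R$.

Let $\Delta=\{12,13,23,24,34\}$. Each $\chi_\alpha:T\to U$ with $\alpha\in\Delta$ is surjective. From the list of characters we also see:

\smallskip
$(\ast)$ If $\alpha,\beta\in\Delta$ are distinct, and $\{\alpha,\beta\}$ is neither $\{12,24\}$ nor $\{13,34\}$, then $(\chi_\alpha,\chi_\beta):T\to U\times U$ is an isomorphism.

\section{Finite Presentation}\label{pres}

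We first treat one root subgroup at a time, using Baumslag's argument.

\begin{lemma}\label{baumslag}
For each $\alpha\in\Delta$, the group $X_\alpha\rtimes T$ is finitely presented.
\end{lemma}

\begin{proof}
In this proof we write $L$, $\chi$ and $\rho$ for $L_\alpha$, $\chi_\alpha$ and $\rho_\alpha$. Begin with the free product $L*T$, and impose the relations
\begin{enumerate}[(i)]
\item $\sigma l\sigma^{-1}=\rho(\sigma)l$, for $\sigma$ in a basis of $\ker\chi$ and $l$ in a basis of $L$.
\end{enumerate}
They then hold for all $\sigma\in\ker\chi$ and $l\in L$. For $\mu\in U$ and $l\in L$, we can therefore define
\[l[\mu]=\tau\,\big(\rho(\tau)^{-1}l\big)\,\tau^{-1},\qquad\text{where }\chi(\tau)=\mu,\]
independently of the choice of $\tau$. The map $l\mapsto l[\mu]$ is a homomorphism, and we call its image $A_\mu$. For all $\tau\in T$,
\[\tau\,l[\mu]\,\tau^{-1}=(\rho(\tau)l)[\chi(\tau)\mu].\]
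Now impose finitely many further relations:
\begin{enumerate}[(i)]
\setcounter{enumi}{1}
\item $[A_1,A_\mu]=1$, for $\mu=x_1^{\epsilon_1}\cdots x_m^{\epsilon_m}$ with each $\epsilon_i\in\{0,1\}$;
\item $l[y_i]=l[1]\,l[x_i]$, for $1\leq i\leq m$ and $l$ in a basis of $L$.
\end{enumerate}
Call the resulting finitely presented group $\Lambda$. There is a surjection $\Lambda\to X_\alpha\rtimes T$ which is the identity on $T$ and sends $l[\mu]$ to $e_\alpha(\mu l)$.

By (ii), relation (iii) holds for every $l\in L$. Conjugating by $T$ gives
\begin{equation}\label{triangle}
l[\mu y_i]=l[\mu]\,l[\mu x_i]\qquad\text{for all }l\in L,\ \mu\in U.
\end{equation}
So each of $A_\mu$, $A_{\mu x_i}$, $A_{\mu y_i}$ lies in the subgroup generated by the other two.

Let $E=\{\mu\in U\mid[A_1,A_\mu]=1\}$. Conjugation shows that $A_\nu$ commutes with $A_{\nu'}$ exactly when $\nu^{-1}\nu'\in E$. In particular $E=E^{-1}$. If $E$ contains two elements of $\{\mu,\mu x_i,\mu y_i\}$, then it contains the third. Since $E=E^{-1}$, the same is true of $\{\mu,\mu x_i^{-1},\mu y_i^{-1}\}$.

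Identify a coset of $\langle x_i,y_i\rangle$ with $\Z^2$. The triples of these two kinds are the triangles of a triangulation of the plane, and any two triangles are joined by a chain in which consecutive triangles share an edge. Hence if $E$ contains $\mu$ and $\mu x_i$, it contains all of $\mu\langle x_i,y_i\rangle$. Starting from (ii) and applying this for $i=1,\dots,m$ in turn, we get $E=U$.

Thus the $A_\mu$ generate an abelian normal subgroup $A$, and $\Lambda=AT$. By \eqref{triangle}, the surjection $L\otimes\Z[U]\to A$ given by $l\otimes\mu\mapsto l[\mu]$ factors through $L\otimes R$. The composite $L\otimes R\to A\to X_\alpha$ is the isomorphism $e_\alpha$. So $A\to X_\alpha$ is injective, and therefore so is $\Lambda\to X_\alpha\rtimes T$.
\end{proof}

\begin{proposition}\label{fp}
The group $G$ is finitely presented.
\end{proposition}

\begin{proof}
Form the free product of the five groups $X_\alpha\rtimes T$, $\alpha\in\Delta$, amalgamated along $T$. It is finitely presented by Lemma \ref{baumslag}. Write $\he_\alpha(\xi)$ and $\hX_\alpha$ for the copies of $e_\alpha(\xi)$ and $X_\alpha$ in this group and in its quotients. Let $\widehat G$ be the quotient by the following finitely many relations.
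\begin{enumerate}[(R1)]
\item $[\he_\alpha(l),\he_\beta(l')]=1$, where $l$ and $l'$ run over bases of $L_\alpha$ and $L_\beta$, and $\{\alpha,\beta\}$ is one of
\[\{12,13\},\quad\{12,34\},\quad\{13,23\},\quad\{13,24\},\quad\{23,24\},\quad\{24,34\}.\]
\item $[\he_{12}(l),\he_{23}(1)]=\he_{13}(l)$ for $l$ in a basis of $V$, and $[\he_{23}(1),\he_{34}(1)]=\he_{24}(1)$.
\end{enumerate}
By \eqref{steinberg} there is a surjection $\widehat G\to G$. We will show that it is injective. Let $\widehat\cN$ be the subgroup generated by the five $\hX_\alpha$. We use the identities
\begin{equation}\label{comm}
[ab,c]=a[b,c]a^{-1}[a,c],\qquad[a,bc]=[a,b]\,b[a,c]b^{-1}.
\end{equation}

\smallskip
\textbf{Step 1:} \emph{For each pair in} (R1), \emph{the subgroups $\hX_\alpha$ and $\hX_\beta$ commute.}

Given $\mu,\nu\in U$, use $(\ast)$ to find $\tau\in T$ with $\chi_\alpha(\tau)=\mu$ and $\chi_\beta(\tau)=\nu$. Conjugating (R1) by $\tau$ shows that $\he_\alpha(\mu L_\alpha)$ commutes with $\he_\beta(\nu L_\beta)$. As $\mu$ and $\nu$ vary, these subgroups generate $\hX_\alpha$ and $\hX_\beta$.

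\smallskip
\textbf{Step 2:} \emph{For all $\xi\in V\otimes R$ and $\eta,\zeta\in R$,}
\[[\he_{12}(\xi),\he_{23}(\eta)]=\he_{13}(\xi\eta),\qquad[\he_{23}(\eta),\he_{34}(\zeta)]=\he_{24}(\eta\zeta).\]

Conjugate the first relation of (R2) by $T$. By $(\ast)$ and the equality $\chi_{13}=\chi_{12}\chi_{23}$, we obtain the first formula for $\xi=\mu l$ and $\eta=\nu$. Here $\mu,\nu\in U$ are arbitrary, and $l$ runs over a basis of $V$ depending on $\mu$ and $\nu$. By Step 1, $\hX_{13}$ commutes with $\hX_{12}$ and with $\hX_{23}$. So \eqref{comm} extends the formula additively, first in $\xi$ and then in $\eta$. The second formula is proved in the same way.

\smallskip
\textbf{Step 3:} \emph{Define $\he_{14}(\xi)=[\he_{13}(\xi),\he_{34}(1)]$. Then for all $\xi\in V\otimes R$ and $\eta\in R$,}
\begin{equation}\label{corner}
[\he_{12}(\xi),\he_{24}(\eta)]=\he_{14}(\xi\eta)=[\he_{13}(\xi),\he_{34}(\eta)].
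\end{equation}

Put $a=\he_{12}(\xi)$, $b=\he_{23}(\eta)$ and $c=\he_{34}(\zeta)$. By Step 2,
\[f:=[a,b]=\he_{13}(\xi\eta),\qquad g:=[b,c]=\he_{24}(\eta\zeta).\]
By Step 1, $a$ commutes with $c$, and $g$ commutes with $f$ and $c$. Hence
\[aga^{-1}=[aba^{-1},c]=[fb,c]=fgf^{-1}[f,c]=g[f,c]=[f,c]g.\]
This says that $[\he_{12}(\xi),\he_{24}(\eta\zeta)]=[\he_{13}(\xi\eta),\he_{34}(\zeta)]$. Setting $\zeta=1$ gives the first equality of \eqref{corner}. Setting $\eta=1$ then gives the second.

\smallskip
\textbf{Step 4:} \emph{Each $\he_{14}(\xi)$ is central in $\widehat\cN$, and $\he_{14}$ is a homomorphism.}

By Step 1, each of $\hX_{12}$, $\hX_{24}$ commutes with each of $\hX_{13}$, $\hX_{34}$. By \eqref{corner}, $\he_{14}(\xi)$ lies both in $\langle\hX_{12},\hX_{24}\rangle$ and in $\langle\hX_{13},\hX_{34}\rangle$. It therefore commutes with all four of these subgroups.

It remains to consider $b=\he_{23}(\eta)$. Put $a=\he_{12}(\xi)$, $g=\he_{24}(1)$ and $f=[a,b]\in\hX_{13}$. Then $b$ commutes with $g$, and $f$ commutes with $a$ and $g$. So
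\[b[a,g]b^{-1}=[bab^{-1},g]=[f^{-1}a,g]=[a,g].\]
Thus $\he_{14}(\xi)=[a,g]$ is central in $\widehat\cN$. Additivity in $\xi$ now follows from \eqref{comm}.

\smallskip
We have shown that all the relations \eqref{steinberg} hold in $\widehat\cN$. They allow us to write any element of $\widehat\cN$ as
\[\he_{12}(\xi_{12})\,\he_{23}(\xi_{23})\,\he_{34}(\xi_{34})\,\he_{13}(\xi_{13})\,\he_{24}(\xi_{24})\,\he_{14}(\xi_{14}).\]
If the image of this element in $G$ is trivial, then reading the matrix one block diagonal at a time shows that every $\xi_{ij}$ is zero. So $\widehat\cN$ injects into $\cN$. Finally, $T$ normalizes $\widehat\cN$, so $\widehat G=\widehat\cN T$. It follows that $\widehat G\to\cN\rtimes T$ is injective.
\end{proof}

\section{Proof of the Main Theorem}\label{final}

Fix a word length $|\cdot|_G$ on $G=G_m$. To apply Proposition \ref{key} to $Y=X_{14}$ we need three facts. Finitely generated subgroups of $Y$ must be thin, confined products must be few, and $Y$ must contain many short independent elements.

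\begin{lemma}\label{thincorner}
Every finitely generated subgroup of $Y$ is thin in $G$.
\end{lemma}

\begin{proof}
It suffices to treat $Y(W')$ with $W'\leq R$ finitely generated. Choose $\mu\in U$ and $k\geq1$ so that $\mu W'$ consists of polynomials in $x_1,\dots,x_m$ of degree less than $2k$ in each variable. Let $\Phi_i=x_i^2+x_i+1$, and put
\[\overline R=\Z[x_1,\dots,x_m]/(\Phi_1^k,\dots,\Phi_m^k).\]
The ideal $J=(\Phi_1,\dots,\Phi_m)$ of $\overline R$ is nilpotent. Hence $x_iy_i=\Phi_i-1$ is a unit of $\overline R$, and we obtain a ring homomorphism $R\to\overline R$. Each $\Phi_i^k$ is monic of degree $2k$, so this homomorphism is injective on $\mu W'$, and therefore on $W'$. Thus $Y(W')$ injects into the image $\overline G$ of $G$ in $GL(d+4,\overline R)$.

Modulo $J$ we have $x_i^3\equiv1$ and $y_i\equiv-x_i^2$. So the sixth power of every monomial is congruent to $1$. The elements of $G$ with height in $6\Z^d$ therefore map into $I+\mathfrak n$, where $\mathfrak n$ is the ring of upper triangular matrices over $\overline R$ with diagonal entries in $J$. The ring $\mathfrak n$ is nilpotent, so $I+\mathfrak n$ is a nilpotent group.

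Consequently $\overline G$ is finitely generated and virtually nilpotent, and it has polynomial growth \cite{Wo68}. The number of elements of $Y(W')$ of length at most $n$ in $G$ is then bounded by a polynomial in $n$.
\end{proof}

\begin{lemma}\label{confined}
For every finite $F\subset G$ there is a constant $D$ such that
\[\kappa_F(n,r)\leq\exp(Dr^{2m}\log n)\qquad\text{whenever }n\geq2\text{ and }1\leq r\leq n.\]
\end{lemma}

\begin{proof}
The constants $D_1$ and $D_2$ below depend only on $m$ and $F$. Let $g=f_1\cdots f_j$ be an $r$-confined product with $j\leq n$. Write $f_i=g_i\sigma_i$ with $g_i\in\cN$ and $\sigma_i\in T$, and put $\tau_i=\sigma_1\cdots\sigma_i$. Then $\|h(\tau_i)\|\leq r$, and
\[g=(I+Z_1)\cdots(I+Z_j)\,\tau_j,\qquad\text{where }I+Z_i=\tau_{i-1}g_i\tau_{i-1}^{-1}.\]

The $g_i$ come from a fixed finite set. Conjugation by $\tau_{i-1}$ acts on each block as in \eqref{torus}. It multiplies the block by a monomial of norm at most $2r$, and by an integer matrix with entries of absolute value at most $r$. So each entry of $Z_i$ is a sum of at most $D_1r$ terms $\pm\mu$, where $\mu\in U$ and $\|\mu\|\leq D_1r$.

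The $Z_i$ are strictly block upper triangular, so a product of any four of them vanishes. Expanding, each entry of $(I+Z_1)\cdots(I+Z_j)$ is a sum of at most $D_2n^3r^3$ terms $\pm\mu$ with $\|\mu\|\leq D_2r$. There are at most $(2D_2r+1)^{2m}$ such monomials. Since $r\leq n$, each entry takes at most
\[(2D_2n^6+1)^{(2D_2r+1)^{2m}}\]
values. There are $(d+4)^2$ entries and at most $(2r+1)^d$ choices for $\tau_j$, and the bound follows.
\end{proof}

\begin{lemma}\label{short}
There is a constant $D'$ such that for every $\mu\in U$, some element $u_\mu\in Y$ has last coordinate $\mu$ and satisfies $|u_\mu|_G\leq D'(1+\|\mu\|)$.
\end{lemma}

\begin{proof}
Let $l_0=(0,1)\in\Z^d\times\Z=V$, and let $\tau=(\mu^{-1},1)\in T$. By \eqref{steinberg} and \eqref{torus},
\[u_\mu:=[\tau e_{12}(l_0)\tau^{-1},\,e_{24}(1)]=e_{14}\big(\mu\rho(\tau)l_0\big).\]
The last coordinate of $\rho(\tau)l_0$ is $1$, and $|\tau|_G$ is at most a constant multiple of $\|\mu\|$.
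\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The algebraic properties of $G=G_m$ were established in Section \ref{groups} and Proposition \ref{fp}. Let $\Gamma$ be commensurable with $G$, let $S$ be a finite generating set of $\Gamma$, and write $b=b_{\Gamma,S}$ and $\lambda=\lambda_{\Gamma,S}$. The elements $e_{34}(1)$ and $(1,x_1)\in T$ generate a copy of $\Z\wr\Z$ in $G$, so $\lambda>1$.

By Lemma \ref{thincorner}, Proposition \ref{key} applies to $Y$. Let $F$ and $C$ be as it provides. Choose $\varepsilon>0$ with
\[CD'\varepsilon\log\lambda\leq\frac1{4m+4}.\]
For large $n$, put $k=\lfloor\varepsilon\log n\rfloor$. Consider the $K=k^m$ elements $u_\mu$ of Lemma \ref{short} for which
\[\mu=x_1^{j_1}\cdots x_m^{j_m},\qquad0\leq j_1,\dots,j_m<k.\]
Their last coordinates are linearly independent over $\Z$, and their total length satisfies $\ell\leq D'k^{m+1}$.

Set $n'=n-C\ell$ and $r=(n')^{1/(2m+1)}$. For large $n$ we have $n'\geq n/2$, and hence $\log(r/C)\geq(\log n)/(2m+2)$. By Lemma \ref{confined},
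\[\kappa_F(n',r)\leq\exp\big(Dn^{2m/(2m+1)}\log n\big).\]
Since $\lambda>1$, it follows that $C\kappa_F(n',r)\leq\frac12\lambda^{n'-C}$ for large $n$. The set $F$ and the constant $C$ do not depend on $K$ or on the $u_\mu$. So Proposition \ref{key}, applied with $n'$ in place of $n$, gives
\[b(n)\geq\tfrac12\,\lambda^{n-C\ell-C}\,(r/C)^{k^m}.\]
Taking logarithms,
\begin{align*}
\log\frac{b(n)}{\lambda^n}&\geq k^m\left(\frac{\log n}{2m+2}-CD'k\log\lambda\right)-C\log\lambda-\log2\\
&\geq\frac{k^m\log n}{4m+4}-C\log\lambda-\log2.
\end{align*}
As $k\sim\varepsilon\log n$, the right side is at least $c(\log n)^{m+1}$ for some $c>0$ and all large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main1}, the correction factor of $(\Gamma,S)$ grows faster than every polynomial. By Lemma \ref{dfinite}, the series $P_{\Gamma,S}$ is not D-finite.
\end{proof}

\end{document}
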